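\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\M{\mathcal{M}}
\def\V{\mathcal{V}}
\def\A{\mathcal{A}}
\def\K{\mathcal{K}}
\def\H{\mathcal{H}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[$(n,k,t)$-sets and interior points of projections]{Sharp thresholds for $(n,k,t)$-sets and for interior points of projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $2\le k<n$ and $t_0=k(n-k-1)+1$. We prove that a subset of $\R^n$ has positive Lebesgue measure if it contains a unit $k$-disk in each direction from a set of positive Riesz $t_0$-capacity. This gives the sharp threshold $t>t_0$ for $(n,k,t)$-sets in all dimensions, proved by Li for $2k>n$ and for $(n,k)=(4,2)$, and it also reaches the endpoint. For compact sets of hyperplanes the condition is necessary as well. We then solve the dual problem. If $E\subset\R^n$ is Borel and $\dim E>m+1$, then almost every projection of $E$ onto an $m$-plane has an interior point, and the exceptional planes form a set of dimension at most $m(n-m)+m+1-\dim E$. This replaces $2m$ by $m+1$ in a theorem of Peres and Schlag, and is sharp for every value of $\dim E$. The proofs remove the translations by means of a quaternionic plurisubharmonic function.
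\end{abstract}
\maketitle

\section{Introduction}
\subsection{$(n,k)$-sets}
Let $G(n,k)$ be the space of $k$-dimensional subspaces of $\R^n$, with distance $d(V,W)=\|\pi_V-\pi_W\|$, and let $D_V$ be the closed unit disk of $V$. Given $\V\subset G(n,k)$, an \emph{$(n,k,\V)$-set} is a subset of $\R^n$ containing a translate of $D_V$ for each $V\in\V$. When $\V=G(n,k)$ it is called an $(n,k)$-set.

For $k=1$ such a set can be null \cite{Bes28}. Positive measure was established by Marstrand \cite{Mar79} for $(n,k)=(3,2)$, by Falconer \cite{Fal80} for $2k>n$, and by Bourgain \cite{Bou91} and R.~Oberlin \cite{Obe10} for $k\gtrsim\log n$.

\subsection{$(n,k,t)$-sets}
How many directions are really needed? Following Li \cite{Li26}, we call an $(n,k,\V)$-set an \emph{$(n,k,t)$-set} if $\dim\V\ge t$, where $\dim$ is Hausdorff dimension. Throughout,
\[
m=n-k,\qquad t_0=k(m-1)+1 .
\]
D.~Oberlin \cite{DObe07} proved positive measure for $t>t_0$ when $m=1$. For $2k>n$, Fraser, Harris and Kroon \cite{FHK22} obtained it for $t>k(m-1)+n/2$, and Li lowered this to $t>t_0$. Li also constructed null $(n,k,t_0)$-sets for all $k\ge2$. For $2k\le n$ he derived the same threshold from a Kakeya estimate in $\R^{m+1}$, which by the work of Wang and Zahl \cite{WZ25} covers $(n,k)=(4,2)$.

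Our first theorem holds in all dimensions and includes the endpoint. Put
\[
I_t(\mu)=\iint d(V,W)^{-t}\,d\mu(V)\,d\mu(W),\qquad \Capa_t(\V)=\sup_\mu I_t(\mu)^{-1},
\]
where $\mu$ runs over probability measures on compact subsets of $\V$. We use the same notation in Euclidean space, and $|\cdot|$ denotes outer Lebesgue measure.

\begin{thm}\label{main}
Let $2\le k<n$. Every $(n,k,\V)$-set $B$ satisfies
\[
|B|\gtrsim_n\Capa_{t_0}(\V)^n .
\]
Moreover, every $(n,k,t)$-set with $t>t_0$ has positive measure.
\end{thm}

Sets of dimension exactly $t_0$ may have positive or zero capacity, and the next result shows that capacity is the right way to tell them apart. For $A\in\R^{m\times k}$ let $V_A=\{(y,Ay):y\in\R^k\}$. For $\A\subset\R^k$ let $\V(\A)$ consist of the $V_A$ such that the last row of $A$ lies in $\A$ and the other entries lie in $[0,1]$.

\begin{thm}\label{converse}
Let $2\le k<n$ and let $\A\subset\R^k$ be compact. A null $(n,k,\V(\A))$-set exists if and only if $\Capa_{t_0}(\V(\A))=0$, and this happens if and only if $\Capa_1(\A)=0$. In particular, a compact $\V\subset G(n,n-1)$ admits a null $(n,n-1,\V)$-set if and only if $\Capa_1(\V)=0$.
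\end{thm}

We do not characterize all direction sets when $k<n-1$.

\subsection{Interior points of projections}
Suppose a null set contains a whole translate of each $V\in\V$. Deleting its rational translates from $\R^n$ leaves a set of full measure whose projection along every $V\in\V$ has empty interior. So the problem above is the top-dimensional case of a question in projection theory: for $E\subset\R^n$, how large is
\[
\mathcal E(E)=\{W\in G(n,m):\pi_WE\text{ has empty interior}\}\,?
\]
For Borel sets with $\dim E>2m$ it is null \cite{FO99,PS00}, and Peres and Schlag \cite{PS00} proved that $\dim\mathcal E(E)\le m(n-m)+2m-\dim E$. Besicovitch sets in $\R^{m+1}$ show, by the construction just described, that $\dim E=m+1$ is not enough. To our knowledge the gap between $m+1$ and $2m$ has remained open for $m\ge2$; see the survey \cite{Mat04}. We close it.

\begin{thm}\label{interior}
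Let $1\le m\le n-2$. If $E\subset\R^n$ is Borel and $\dim E>m+1$, then
\begin{equation}\label{exceptional}
\dim\mathcal E(E)\le m(n-m)+m+1-\dim E .
\end{equation}
In particular, $\pi_WE$ has an interior point for almost every $W\in G(n,m)$. For every $s\in[m+1,n]$ there is a compact set $E$ of dimension $s$ for which equality holds in \eqref{exceptional}.
\end{thm}

The right side of \eqref{exceptional} equals $t_0$ when $\dim E=n$. Note that the Peres--Schlag bound is empty when $n\le2m$.

\subsection{Maximal operators}
Theorem \ref{main} comes from an estimate for
\[
\M^{n,k}f(V)=\sup_{x\in\R^n}\int_{x+D_V}f\,d\H^k .
\]

\begin{thm}\label{maximal}
Let $2\le k<n$. For $0\le f\in C_c^\infty(\R^n)$ and $\lambda>0$,
\[
\Capa_{t_0}\{V:\M^{n,k}f(V)>\lambda\}\lesssim_n\lambda^{-1}\|f\|_{L^n}.
\]
Consequently $\|\M^{n,k}f\|_{L^1(\mu)}\lesssim_\mu\|f\|_{L^n}$ for every Frostman measure $\mu$ of exponent $t>t_0$.
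\end{thm}

We do not claim that the exponent $n$ is optimal.

Li removes the supremum over $x$ by an $L^2$ positivity argument, and shows that the analogous reduction fails in $L^p$ when $2k\le n$. We pass instead to the space of $n\times3$ matrices. There we construct a plurisubharmonic function $u\le0$ with $\|u\|_{L^1}\lesssim\|f\|_{L^n}$ such that $u\lesssim-\M^{n,k}f(V)$ at every matrix whose columns lie in $V$. No translations remain in this statement, and there is no logarithmic loss.

The plan imitates Dvir's argument \cite{Dvi09} in finite fields, with $u$ in the role of the leading part of his polynomial. Quaternionic plurisubharmonic functions and their Monge--Amp\`ere operator are due to Alesker \cite{Ale03}, and Lemma \ref{envelope} adapts standard envelope arguments going back to \cite{BT76}. Alesker's papers are also cited in X.~Wang's account \cite{Wan26} of OpenAI's work on local smoothing, a problem known to contain the Kakeya problem. We therefore claim no priority for bringing this theory to Kakeya-type questions.

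For the same reason the tube estimate in Lemma \ref{tubes} is presented only as a tool. In $\R^3$, with a loss $\delta^{-\epsilon}$, it is proved in \cite{OAI26}. Together with Li's conditional theorem it gives the case $t>t_0$ of Theorem \ref{main} again, but its logarithmic loss rules out the endpoint. None of our proofs depends on these works.

\subsection*{Organization}
Section \ref{sec-removal} constructs $u$. Section \ref{sec-maximal} deduces Theorem \ref{maximal} and the tube estimate. Theorems \ref{main} and \ref{converse} are proved in Section \ref{sec-sets}, and Theorem \ref{interior} in Section \ref{sec-projections}.

\section{Removing the translations}\label{sec-removal}
\subsection{Plurisubharmonic functions}
Let $\HH$ be the quaternions, with basis $(e_0,e_1,e_2,e_3)=(1,\mathbf i,\mathbf j,\mathbf k)$, and let $X=(\im\HH)^n$. A point $q\in X$ is a real $n\times3$ matrix with rows $q_1,\dots,q_n\in\R^3$, and $|q|$ is its Euclidean norm.

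A continuous function $u$ on an open subset of $X$ is \emph{psh} if
\[
h\mapsto u(q+\im(hv)),\qquad h\in\HH=\R^4,
\]
is subharmonic for all $q\in X$ and $v\in\HH^n$. The class is preserved by sums, maxima, translations and the maps $q\mapsto Tq$ with $T\in GL_n(\R)$. Taking for $v$ a coordinate vector, we see that a psh function is subharmonic in each row, and hence subharmonic on $X$.

For $u\in C^2$ define a symmetric operator $Hu(q)$ on $\HH^n=\R^{4n}$ by
\[
\langle Hu\,v,v\rangle=\Delta_vu=\sum_{\beta=0}^3D^2u\,[\im(e_\beta v),\im(e_\beta v)].
\]
Then $u$ is psh exactly when $Hu\ge0$. The form $\Delta_vu$ is unchanged when $v$ is multiplied on the left by a unit quaternion. So the eigenvalues of $Hu$ occur in groups of four. We take one from each group, and write $\sigma_j$ for their elementary symmetric functions and $\det=\sigma_n$. By Newton's identities, $\sigma_j(Hu)$ is a homogeneous polynomial of degree $j$ in $D^2u$. If $0\le S\le S'$ are two operators of this type, then $\det S\le\det S'$.

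We need three computations. First, $\sum_\beta|\im(e_\beta v)|^2=3|v|^2$, so $H(|q|^2)=6I$.

Second, take $v=q$. Then $\im(e_0q)=q$, while the other three vectors $\im(e_\beta q)$ are orthogonal to $q$ and their squared lengths add up to $2|q|^2$. For a radial function this gives $\Delta_qF=r^2F''+2rF'$, where $r=|q|$. Hence
\begin{equation}\label{fundamental}
\Delta_v(|q|^{-1})=0\quad\text{at the point }q=v .
\end{equation}

Third, write $q=x\mathbf i+y\mathbf j=(x,y)$ with $x\in\R^n$ and $y\in\C^n$. If $h=h'+h''\mathbf j$ and $v=v'+v''\mathbf j$ with complex components, then
\begin{equation}\label{product}
\im(hv)=\big(\im(h'v'-h''\bar v''),\ h'v''+h''\bar v'\big).
\end{equation}
For a function $\ell$ of $y$ alone, $\Delta_v\ell$ is therefore four times the sum of the values of its Levi form at $v''$ and at $\bar v'$. In particular, let $r^2=|y|^2+\eta^2$ and $\ell=\log r^2$. Then
\begin{equation}\label{eigen}
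H\ell\text{ has eigenvalues }4r^{-2}\ (n-1\text{ times})\text{ and }4\eta^2r^{-4}.
\end{equation}

\begin{lem}\label{trace}
Let $d\in\{3,4\}$ and let $w\le0$ be subharmonic on $B(0,4)\subset\R^d$. Let $\sigma$ be a probability measure on $\overline B(0,2)$ such that $\int|p-z|^{2-d}\,d\sigma(p)\le\Lambda$ for all $z$. Then
\[
\int|w|\,d\sigma\lesssim\Lambda\inf_{B(0,2)}|w| .
\]
\end{lem}
\begin{proof}
Note that $\Lambda\gtrsim1$. By the Riesz decomposition it suffices to consider the cases where $-w$ is harmonic or is a Green function $\mathcal G(\cdot,z)$ of the ball. Harnack's inequality handles the first case, and the second when $|z|>3$. For $|z|\le3$ and $|p|\le2$ we have $1\lesssim\mathcal G(p,z)\lesssim|p-z|^{2-d}$.
\end{proof}

\subsection{An obstacle problem}
\begin{lem}\label{envelope}
Let $\psi\in C_c^\infty(X)$, $\psi\le0$, and let $\epsilon>0$. There is a compactly supported $C^{1,1}$ function $\phi\le\psi$ such that $\phi+\epsilon|q|^2/6$ is psh and
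\[
\epsilon^n\,|\{\phi<0\}|\le\int_{\{\psi<0,\ \epsilon I+H\psi\ge0\}}\det(\epsilon I+H\psi).
\]
\end{lem}
\begin{proof}
Call a continuous $w\le\psi$ admissible if $w+\epsilon|q|^2/6$ is psh, and let $\phi$ be the supremum of the admissible functions. If $q_0$ is far from $\supp\psi$, then $-\epsilon|q-q_0|^2/6$ is admissible. So $\phi$ has compact support.

If $w$ is admissible, so is $w(\cdot+z)-\|\nabla\psi\|_\infty|z|$. Thus $\phi$ is Lipschitz, and being a continuous supremum it is admissible. The function $\frac12(\phi(\cdot+z)+\phi(\cdot-z))-\|D^2\psi\|_\infty|z|^2$ is then admissible too, so $D^2\phi$ is bounded above. Since $\Delta\phi$ is bounded below, $\phi\in C^{1,1}$. Also $\epsilon I+H\phi\ge0$ almost everywhere.

Next, $\det(\epsilon I+H\phi)=0$ almost everywhere on $\{\phi<\psi\}$. Otherwise there is a point $q_0$ of this set where $\phi$ has a second order Taylor polynomial $P$ with $\epsilon I+HP>0$. Put $P'=P-\gamma|q-q_0|^2+\gamma\rho^2/4$, choosing first $\gamma$ and then $\rho$ small. Then $\epsilon I+HP'\ge0$, $P'<\psi$ on $B(q_0,\rho)$, and $P'<\phi$ on the boundary of this ball. Replacing $\phi$ by $\max(\phi,P')$ in the ball gives an admissible function that exceeds $\phi$ at $q_0$, a contradiction.

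Finally we claim that
\begin{equation}\label{null}
\int_X\big(\det(\epsilon I+H\phi)-\epsilon^n\big)=0 .
\end{equation}
After mollifying, it suffices to show $\int\sigma_j(H\phi)=0$ for $\phi\in C_c^\infty$ and $1\le j\le n$. By Fourier inversion this is a multiple of an integral over $\zeta^1+\dots+\zeta^j=0$, where $\zeta^i\in X$. The integrand is $\prod_i\widehat\phi(\zeta^i)$ times the polarization of $\sigma_j$ at the Hessians $\zeta^i\otimes\zeta^i$. The Hessian $\sum_i\tau_i\,\zeta^i\otimes\zeta^i$ corresponds to the form
\[
v\mapsto\sum_{i=1}^j\tau_i\Big|\sum_{a=1}^nv_a\overline{\zeta^i_a}\Big|^2 .
\]
As the $\zeta^i$ sum to zero, this form has real rank at most $4(j-1)$. So its $\sigma_j$ vanishes for all $\tau$, the polarization vanishes, and \eqref{null} follows.

Almost everywhere we have $D^2\phi=0$ on $\{\phi=0\}$ and $D^2\phi=D^2\psi$ on $\{\phi=\psi\}$. Thus \eqref{null} gives
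\[
\epsilon^n|\{\phi<0\}|=\int_{\{\phi<0\}}\det(\epsilon I+H\phi)=\int_{\{\phi=\psi<0\}}\det(\epsilon I+H\psi),
\]
and $\epsilon I+H\psi\ge0$ almost everywhere on the last set.
\end{proof}

\subsection{The main construction}
For an ellipsoid $K\subset\R^n$ centered at the origin, put
\[
\M_Kf=\sup_{x\in\R^n}\frac1{|K|}\int_{x+K}f .
\]
Fix $R=10n$.

\begin{prop}\label{removal}
Let $0\le f\in C_c^\infty(\R^n)$ and $0<\delta<1$. There is a psh function $u\le0$ on $B(0,2R)\subset X$ with the following properties.
\begin{enumerate}
\item $\|u\|_{L^1(B(0,2R))}\le C\|f\|_{L^n}$, where $C$ depends only on $n$.
\item If $K=T\,B(0,1)$ is an ellipsoid with $B(0,\delta)\subset K\subset B(0,2)$, then $u(q)\le-\M_Kf$ whenever $|T^{-1}q|<R$.
\end{enumerate}
\end{prop}
\begin{proof}
By homogeneity we may assume $\|f\|_{L^n}=c_0$, a small constant depending on $n$. Constants written $C_f$ depend on $f$ and $n$. All others depend only on $n$.

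\smallskip\noindent\emph{Step 1: the obstacle.}
Fix a smooth concave nondecreasing $\chi$ with $\chi(s)=s+\frac12$ for $s\le-1$ and $\chi(s)=0$ for $s\ge0$. Let $0<\eta<1/100$, let $r$ and $\ell$ be as in \eqref{eigen}, and put
\[
\theta(y)=\chi\big(\ell(y)-\log\eta\big),\qquad\psi(x,y)=f(x)\theta(y).
\]
Then $\theta$ is supported in $\{|y|\le\sqrt\eta\}$, and
\begin{equation}\label{deep}
\theta(y)\le-\tfrac12\log(1/\eta)\quad\text{for }|y|\le\eta .
\end{equation}
On the support of $\theta$ we have $1+|\theta|+|\nabla\theta|\lesssim1/r$. Since $0\le\chi'\le1$ and $\chi''\le0$, we also have $H\theta\le H\ell$. So for $\epsilon\le1$,
\[
\epsilon I+H\psi\le f\,H\ell+C_fr^{-1}I\quad\text{on }\{\psi<0\}.
\]
Where the left side is nonnegative, \eqref{eigen} bounds its determinant by
\[
Cf(x)^n\eta^2r^{-2n-2}+C_fr^{1-2n}.
\]
The integral of this over $\supp f\times\{|y|\le\sqrt\eta\}$ is at most $Cc_0^n+C_f\sqrt\eta$. We now fix $\eta$ so small that the second term is at most $c_0^n$.

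Choose $\rho>2$ with $\supp f\subset B(0,\rho-2)$, and let $L=10+2\rho/\delta$ and $\epsilon=L^{-3}$. Lemma \ref{envelope} gives $\phi\le\psi$ with
\begin{equation}\label{mass}
L^{-3n}|\{\phi<0\}|\le Cc_0^n .
\end{equation}
On $B(0,6L)$ the function $U=\phi+\epsilon(|q|^2-36L^2)/6$ is psh and satisfies $U\le\psi\le0$.

\smallskip\noindent\emph{Step 2: near one translate.}
Let $|x|\le\rho+6$ and $|y|\le3$. By \eqref{product} with $v=y\mathbf j$, the function
\[
w(h',h'')=U\big(x-\im(h''\bar y),\,h'y\big)
\]
is subharmonic and nonpositive on $B(0,4)\subset\C^2$. The uniform probability measure on $\{|h'|=\eta/3,\ |h''|\le1\}$ satisfies the hypothesis of Lemma \ref{trace} with $\Lambda\lesssim\log(1/\eta)$. On its support \eqref{deep} applies. The two logarithms cancel, and we obtain
\begin{equation}\label{near}
U(x,y)=w(1,0)\le-c\int_{|h''|\le1}f\big(x-\im(h''\bar y)\big)\,dh'' .
\end{equation}

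Now fix $K=TB(0,1)$ as in (2). Let $a=\M_Kf$, attained at a center $x_0$ with $|x_0|\le\rho$. Average \eqref{near} over $x\in x_0+3K$ and $\re y,\im y\in K$. For such $y$ we have $\im(h''\bar y)\in2K$, so the argument of $f$ covers $x_0+K$ as $x$ varies. The average of $U$ is therefore at most $-ca$.

Put $\widetilde U(p)=U(x_0\mathbf i+Tp)$. This is psh and nonpositive on a neighborhood of $\{|p|\le2L\}$, and we have shown that $\int_{B(0,4)}\widetilde U\le-ca$. The mean value inequality on the balls $B(p,5)$ gives
\[
\widetilde U(p)\le-c_1a\quad\text{for }|p|\le1 .
\]

\smallskip\noindent\emph{Step 3: far from the translate.}
Let $b(p)=-c_1a\big(|p|^{-1}-(2L)^{-1}\big)$. Then $\widetilde U\le b$ on the boundary of the shell $\{1<|p|<2L\}$.

For $\gamma>0$, the function $\widetilde U+\gamma|p|^2-b$ has no local maximum in the shell. Indeed, at a point $p$ restrict it to $h\mapsto p+\im(hp)$. The first term is subharmonic, and by \eqref{fundamental} the rest has positive Laplacian at $h=0$. Letting $\gamma\to0$ we get $\widetilde U\le b$ in the shell. Hence $\widetilde U(p)\le-c_1a/(2L)$ for all $|p|\le L$.

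Since $|T^{-1}x_0|\le\rho/\delta\le L/2$, it follows that
\begin{equation}\label{far}
U(q)\le-\frac{c_1}{2L}\M_Kf\quad\text{whenever }|T^{-1}q|\le L/2 .
\end{equation}
The center $x_0$ has disappeared.

\smallskip\noindent\emph{Step 4: rescaling.}
On $B(0,6)$ consider the nonpositive psh function
\[
U_1(q)=L\,U(Lq)=L\phi(Lq)+|q|^2/6-6 .
\]
If $c_0$ is small enough, \eqref{mass} provides a point $q_0\in B(0,1)$ with $\phi(Lq_0)=0$, so that $U_1(q_0)\ge-6$. The mean value inequality on $B(q_0,5)$ gives $\|U_1\|_{L^1(B(0,4))}\le C$. By \eqref{far}, $U_1(q)\le-\frac12c_1\M_Kf$ when $|T^{-1}q|\le\frac12$. The function $u(q)=2c_1^{-1}U_1(q/(2R))$ has both required properties.
\end{proof}

\section{Maximal operators}\label{sec-maximal}
\subsection{Planes}
\begin{proof}[Proof of Theorem \ref{maximal}]
Let $\mu$ be a probability measure on a compact subset of $\{\M^{n,k}f>\lambda\}$. We must show that
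\begin{equation}\label{goal}
\lambda\lesssim I_{t_0}(\mu)\|f\|_{L^n}.
\end{equation}
Up to permutations of the coordinates, $G(n,k)$ is covered by the bi-Lipschitz chart $\{V_A:|A_{ij}|\le1\}$. So we may regard $\mu$ as a measure on this set of matrices.

Let $K_V$ be the ellipsoid with semiaxes $2$ along $V$ and $\delta$ along $V^\perp$. If $\delta$ is small in terms of $f$ and $\lambda$, then $\M_{K_V}f\ge c\lambda$ for all $V\in\supp\mu$. Take $u$ from Proposition \ref{removal} and put $w=\max(u/(c\lambda),-1)$. This function is psh,
\begin{equation}\label{wL1}
-1\le w\le0,\qquad\|w\|_{L^1(B(0,2R))}\lesssim\lambda^{-1}\|f\|_{L^n},
\end{equation}
and $w(q)=-1$ whenever the columns of $q$ lie in some $V\in\supp\mu$.

For $y\in\R^{k\times2}$ and $Z\in\R^{m\times2}$, let $w(y,Z)$ be the value of $w$ at the matrix $\left(\begin{smallmatrix}y&0\\Z&0\end{smallmatrix}\right)$. Fix a closed ball $Y$ of rank two matrices such that $|y|\le1$ and $|Ay|\le1$ for all $y\in Y$ and all $A$ in the chart. Let $\mu_y$ be the image of $\mu$ under $A\mapsto Ay$. Fix a smooth cutoff $\chi$ that equals $1$ for $|Z|\le1$ and is supported in $|Z|<3/2$. Then $\int\chi\,w(y,\cdot)\,d\mu_y=-1$ for each $y\in Y$, so
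\begin{equation}\label{CS}
|Y|^2\le\int_Y\|\chi\,w(y,\cdot)\|_{H^{1/2}}^2\,dy\cdot\int_Y\|\mu_y\|_{H^{-1/2}}^2\,dy .
\end{equation}

\smallskip\noindent\emph{The first factor.}
A subharmonic function $g$ on $B(0,2)\subset\R^3$ with $-1\le g\le0$ satisfies $2|\nabla g|^2\le\Delta(g^2+2g)$. Integrating against a cutoff gives
\[
\|g\|_{H^1(B(0,3/2))}^2\lesssim\int_{B(0,2)}|g| .
\]
The left side controls the squared $H^{1/2}$ norm of a cutoff of $g$ on the plane $\R^2\times\{0\}$.

The squared $H^{1/2}$ norm on $\R^{m\times2}$ is comparable to the sum over the rows of the squared norm in that row, integrated in the other rows. So the first factor in \eqref{CS} is controlled by $m$ integrals of $|w|$. In each of them one row ranges over $B(0,2)$ and every other row over the disk $B(0,2)\cap(\R^2\times\{0\})$. A disk in $\R^3$ has bounded Newtonian potential. Applying Lemma \ref{trace} one row at a time, and then \eqref{wL1}, we bound the first factor by $C\lambda^{-1}\|f\|_{L^n}$.

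\smallskip\noindent\emph{The second factor.}
We have $\widehat{\mu_y}(\zeta)=\widehat\mu(\zeta y^T)$. So the second factor equals $\int|\widehat\mu|^2\,d\kappa$, where $\kappa$ is the image of $\langle\zeta\rangle^{-1}d\zeta\,dy$ on $\R^{m\times2}\times Y$ under $(\zeta,y)\mapsto\zeta y^T$. We claim that
\begin{equation}\label{kappa}
\kappa(B(\Xi,1))\lesssim\langle\Xi\rangle^{1-k},\qquad\Xi\in\R^{m\times k}.
\end{equation}
If $|\zeta y^T-\Xi|\le1$, then the longest row of $\Xi$ lies within distance $1$ of the column span of $y$. This confines $y$ to a set of measure $\lesssim\langle\Xi\rangle^{2-k}$. Given $y$, the matrix $\zeta$ lies in a ball of bounded radius, and $\langle\zeta\rangle\sim\langle\Xi\rangle$. This proves \eqref{kappa}.

Since $\mu$ lies in a fixed compact set, $|\widehat\mu|^2\lesssim|\widehat\mu|^2*\beta$ for a fixed rapidly decreasing $\beta$. Together with \eqref{kappa} this gives
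\[
\int|\widehat\mu|^2\,d\kappa\lesssim\int|\widehat\mu(\Xi)|^2|\Xi|^{1-k}\,d\Xi\sim I_{t_0}(\mu),
\]
because $t_0-km=1-k$. Inserting both bounds in \eqref{CS} proves \eqref{goal}.

For the last assertion, let $\mu(B(V,r))\lesssim r^t$ with $t>t_0$. If $\K$ is compact, then $\int_\K d(V,W)^{-t_0}d\mu(W)\lesssim\mu(\K)^{1-t_0/t}$, and so $\mu(\K)\lesssim\Capa_{t_0}(\K)^{t/t_0}$. Thus $\M^{n,k}$ maps into weak $L^{t/t_0}(\mu)$, which embeds in $L^1(\mu)$.
\end{proof}

\subsection{Tubes}
For $\omega\in S^{n-1}$ let $K_{\omega}$ be the ellipsoid with semiaxis $2$ along $\omega$ and semiaxes $\delta$ across it. Put $\K_\delta f(\omega)=\M_{K_\omega}f$.

\begin{lem}\label{tubes}
Let $n\ge2$ and $0<\delta<1/2$. For bounded measurable $U\subset\R^n$ and $\lambda>0$,
\[
|\{\omega\in S^{n-1}:\K_\delta1_U(\omega)>\lambda\}|\lesssim_n\log^{n(n-1)}(1/\delta)\,\lambda^{-n}|U| .
\]
\end{lem}
\begin{proof}
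Let $0\le f\in C_c^\infty$ and take $u$ from Proposition \ref{removal}. Let $\omega$ be parallel to $(1,a_2,\dots,a_n)$ with $|a_i|\le1$. Then $u(q)\le-\K_\delta f(\omega)$ whenever
\[
\tfrac12\le|q_1|\le1,\qquad|q_i-a_iq_1|\le\delta\quad(2\le i\le n).
\]
Fix $q_1$. Choose each $a_i$ uniformly in $[-1,1]$ and each $q_i-a_iq_1$ uniformly in $B(0,\delta)$, all independently. The law of each $q_i$ has Newtonian potential $\lesssim\log(1/\delta)$. Apply Lemma \ref{trace} in rows $2,\dots,n$, integrate in $q_1$, and sum over permutations of the coordinates. This gives
\begin{equation}\label{tubeL1}
\|\K_\delta f\|_{L^1(S^{n-1})}\lesssim\log^{n-1}(1/\delta)\,\|f\|_{L^n},
\end{equation}
and by approximation the same holds for indicator functions.

Suppose the set in the lemma has normalized measure $\tau>0$. By a random choice, some $N=\lceil1/\tau\rceil$ rotated copies of it cover half the sphere. Apply \eqref{tubeL1} to the union of the corresponding copies of $U$. We get $\lambda\lesssim\log^{n-1}(1/\delta)(N|U|)^{1/n}$, as required.
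\end{proof}

\section{$(n,k,t)$-sets}\label{sec-sets}
\subsection{From maximal estimates to positive measure}
\begin{proof}[Proof of Theorem \ref{main}]
Let $O\supset B$ be open, and let $\V_O$ be the set of $V$ such that $O$ contains a translate of $D_V$. It is open and contains $\V$. If $\K\subset\V_O$ is compact, then a single compact set $O'\subset O$ contains a translate of $D_V$ for every $V\in\K$. Choose $f\in C_c^\infty$ with $1_{O'}\le f\le1_O$. Then $\M^{n,k}f\gtrsim1$ on $\K$, and Theorem \ref{maximal} gives
\[
\Capa_{t_0}(\V_O)\lesssim|O|^{1/n}.
\]
This proves the first assertion. If $|B|=0$, take open sets $O_j\supset B$ with $|O_j|\to0$. Then $\bigcap_j\V_{O_j}$ is a Borel set of capacity zero containing $\V$. By Frostman's lemma its dimension is at most $t_0$.
\end{proof}

\subsection{Null sets at the endpoint}
The construction below adapts Lyons' capacity estimate for percolation on trees \cite{Lyo92}, which Bateman and Katz \cite{BK08} applied to Kakeya sets.

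\begin{proof}[Proof of Theorem \ref{converse}]
Suppose $\A$ carries a probability measure of finite $1$-energy. Its product with Lebesgue measure on $[0,1]^{t_0-1}$ has finite $t_0$-energy, because $\int(|x-x'|+r)^{-t_0}dx\lesssim1/r$ over that cube. So $\Capa_{t_0}(\V(\A))>0$, and by Theorem \ref{main} there is no null $(n,k,\V(\A))$-set.

It remains to construct a null set when $\Capa_1(\A)=0$. It suffices to find $b:\A\to\R$ for which
\begin{equation}\label{nullset}
\{(y,\ a\cdot y+b(a)):|y|\le1,\ a\in\A\}
\end{equation}
is null in $\R^{k+1}$, since we can then insert a factor $\R^{m-1}$. We treat separately the part of $\A$ in each half-open unit cube $Q_0$, and consider only those decimal subcubes of $Q_0$ that meet $\A$.

Attach to the cubes $Q$ independent variables $\xi_Q$, uniform on $[-1,1]$. Let $Q_j(a)$ be the cube of side $10^{-j}$ containing $a$, and put
\[
b(a)=L\sum_{j\ge1}10^{-j}\xi_{Q_j(a)},\qquad L=100\sqrt k .
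\]
Fix $|y|\le1$ and $J\ge1$. For a cube $Q$ of side $10^{-J}$ with center $a_Q$, let $S_Q$ be the interval of radius $10^{-J}L/8$ centered at $a_Q\cdot y+L\sum_{j\le J}10^{-j}\xi_{Q_j(a_Q)}$. It contains $a\cdot y+b(a)$ for all $a\in Q\cap\A$. For a larger cube let $S_Q$ be the union of $S_{Q'}$ over its children $Q'$. Put $M_Q=\mathbb E|S_Q|$.

Let $Q$ have side $\ell>10^{-J}$. Up to a shift common to all its children,
\[
S_{Q'}=(L\ell/10)\,\xi_{Q'}+R_{Q'},\qquad R_{Q'}\subset[-L\ell/40,L\ell/40],
\]
where the $\xi_{Q'}$ and $R_{Q'}$ are all independent. Averaging over the $\xi_{Q'}$ gives $\mathbb E|S_{Q'}\cap S_{Q''}|\gtrsim M_{Q'}M_{Q''}/\ell$ for $Q'\ne Q''$. There are at most $10^k$ children. So, with $\Sigma=\sum M_{Q'}$ and $p_{Q'}=M_{Q'}/\Sigma$,
\[
M_Q\le\Sigma-\frac c\ell\sum_{Q'\ne Q''}M_{Q'}M_{Q''}.
\]
Taking reciprocals and using $1/\Sigma=\sum p_{Q'}^2/M_{Q'}$, we get
\begin{equation}\label{recursion}
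\frac1{M_Q}\ge\sum_{Q'}\frac{p_{Q'}^2}{M_{Q'}}+\frac c\ell\sum_{Q'\ne Q''}p_{Q'}p_{Q''}.
\end{equation}

Let $\mu_Q$ be normalized Lebesgue measure when $Q$ has side $10^{-J}$, and let $\mu_Q=\sum p_{Q'}\mu_{Q'}$ otherwise. Let $I^*$ be the energy for the kernel $1/\ell(a,a')$, where $\ell(a,a')$ is the side of the smallest decimal cube containing $a$ and $a'$. Since $k\ge2$, we have $1/M_Q\gtrsim I^*(\mu_Q)$ for the smallest cubes. By \eqref{recursion} and induction this holds for all $Q$, with a constant independent of $J$.

Grouping pairs by their distance and applying Cauchy--Schwarz to adjacent cubes gives
\[
I_1(\mu)\lesssim\sum_{j\ge0}10^j\sum_{Q\text{ of side }10^{-j}}\mu(Q)^2\lesssim I^*(\mu).
\]
So $M_{Q_0}$ is bounded by a constant times the $1$-capacity of the closed $\sqrt k\,10^{-J}$-neighborhood of $\A$. This tends to $\Capa_1(\A)=0$ as $J\to\infty$, uniformly in $y$. By Fubini's theorem the set \eqref{nullset} is almost surely null.

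Finally, a compact subset of $G(n,n-1)$ is a finite union of sets that have the form $\V(\A)$ after permuting the coordinates. This gives the last assertion.
\end{proof}

\section{Projections}\label{sec-projections}
\subsection{From maximal estimates to interior points}
We factor a projection through $\R^{m+1}$, as in the lifting argument of \cite{Bou91,Li26}. We do not try to show that the projected measure has a continuous density. Instead we apply Lemma \ref{tubes} to the sets where its dyadic pieces are large.

\begin{proof}[Proof of \eqref{exceptional}]
Fix $m+1<s<\dim E$ and put $\gamma=s-m-1$. Choose a probability measure $\nu$ on a compact subset of $E$ with $I_s(\nu)<\infty$. After rescaling, $\supp\nu\subset B(0,1/2)$.

Let $P:\R^n\to\R^{m+1}$ be the projection onto the first coordinates. For $g\in SO(n)$ let $\nu_g$ be the image of $\nu$ under $Pg$, and let $W_g=g^{-1}(\R^m\times\{0\})$. Call a line in $\R^{m+1}$ vertical if it is parallel to the last axis. If all lines in a nonempty open family of vertical lines meet $\supp\nu_g$, then $W_g\notin\mathcal E(E)$.

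Fix a real radial $\Phi\in C_c^\infty(B(0,1/4))$ on $\R^{m+1}$ with $\widehat\Phi(\xi)=1+O(|\xi|^n)$. Put $\Phi_j=2^{j(m+1)}\Phi(2^j\cdot)$ and
\[
S_j(g,x)=\Phi_j*\nu_g(x),\qquad F_j=S_j-S_{j-1}\quad(j\ge1).
\]
These functions vanish for $|x|\ge1$. Give $SO(n)$ a bi-invariant metric, and let $F_j^*(g,x)$ be the supremum of $|F_j(g',x')|$ over $d(g,g')\le2^{-j}$ and $|x-x'|\le2^{-j}$.

\smallskip\noindent\emph{Step 1: an $L^2$ estimate.}
We claim that
\begin{equation}\label{L2}
\int_{SO(n)}\int F_j^*(g,x)^2\,dx\,dg\lesssim2^{-j\gamma}.
\end{equation}
Let $p$ be a polynomial, let $\varphi\in C_c^\infty$ satisfy $\widehat\varphi(\xi)=O(|\xi|^n)$, and let $\varphi_j=2^{j(m+1)}\varphi(2^j\cdot)$. Then $|\widehat{\varphi_j}(\xi)|^2\lesssim(2^{-j}|\xi|)^\gamma$. By Plancherel's theorem and polar coordinates,
\[
\int_{SO(n)}\|\varphi_j*(Pg)_*(p\nu)\|_2^2\,dg\lesssim2^{-j\gamma}\int_{\R^n}|\widehat{p\nu}(\xi)|^2|\xi|^{\gamma+m+1-n}\,d\xi\lesssim2^{-j\gamma}I_s(\nu).
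\]
Now $F_j$ has this form. Each derivative of $F_j$ of order $l$, in $x$ and along invariant vector fields of $SO(n)$, is a finite sum of such expressions with coefficients $O(2^{jl})$. So \eqref{L2} follows from the Sobolev inequality on balls of radius comparable to $2^{-j}$ in $SO(n)\times\R^{m+1}$.

\smallskip\noindent\emph{Step 2: the bad rotations.}
Fix a small $\epsilon>0$. Let $\mathcal B_j$ be the set of $g$ for which at least one of the following holds:
\begin{enumerate}
\item[(a)] $\|F_j(g,\cdot)\|_2>2^{-\epsilon j}$;
\item[(b)] $\H^1\{x\in\ell:|F_j(g,x)|>2^{-\epsilon j}\}>2^{-\epsilon j}$ for some vertical line $\ell$.
\end{enumerate}
Put $U_j(g)=\{x:F_j^*(g,x)>2^{-\epsilon j}\}$. By \eqref{L2}, $\int|U_j(g)|\,dg\lesssim2^{-j(\gamma-2\epsilon)}$.

Let $g$ be within distance $2^{-j}$ of $\mathcal B_j$, and let $e$ be the vertical unit vector. Then
\[
\|F_j^*(g,\cdot)\|_2>2^{-\epsilon j}\qquad\text{or}\qquad\K_{2^{-j}}1_{U_j(g)}(e)\gtrsim2^{-\epsilon j}.
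\]
By \eqref{L2}, the first alternative holds on a set of Haar measure $\lesssim2^{-j(\gamma-2\epsilon)}$. For the second, note that $U_j(\rho g)=\rho\,U_j(g)$ for $\rho\in SO(m+1)$. Averaging over $\rho$ and using Lemma \ref{tubes} in $\R^{m+1}$, we bound its Haar measure by
\[
Cj^{m(m+1)}2^{(m+1)\epsilon j}\int|U_j(g)|\,dg\lesssim2^{-j(\gamma-C\epsilon)}.
\]
Thus $\mathcal B_j$ is covered by $O(2^{j(D-\gamma+C\epsilon)})$ balls of radius $2^{-j}$, where $D=\dim SO(n)$. Hence $\mathcal B=\limsup_j\mathcal B_j$ has dimension at most $D-\gamma+C\epsilon$.

\smallskip\noindent\emph{Step 3: the good rotations.}
Let $g\notin\mathcal B$. Since (a) fails for large $j$, the functions $S_j(g,\cdot)$ converge in $L^2$ to a density of $\nu_g$, which has integral $1$. By Fubini's theorem there is $c=c(g)>0$ such that, for every large $J$, some vertical line $\ell$ satisfies
\begin{equation}\label{goodline}
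\H^1\{x\in\ell:S_J(g,x)>2c\}>c .
\end{equation}
Fix $J$ so large that $\sum_{j>J}2^{-\epsilon j}<c$ and $g\notin\mathcal B_j$ for all $j>J$. Since $S_J$ is continuous, \eqref{goodline} holds for a nonempty open family of vertical lines.

Because (b) fails, each of these lines contains a point $x$ with $S_J(g,x)>2c$ and $|F_j(g,x)|\le2^{-\epsilon j}$ for all $j>J$. Then $\Phi_j*\nu_g(x)>c$ for all $j>J$, so $x\in\supp\nu_g$. Therefore $W_g\notin\mathcal E(E)$.

We have shown that the preimage of $\mathcal E(E)$ under $g\mapsto W_g$ lies in $\mathcal B$. This map is a smooth fibration with fibers of dimension $D-m(n-m)$. So the product inequality for Hausdorff dimension gives
\[
\dim\mathcal E(E)\le m(n-m)-\gamma+C\epsilon .
\]
Let $\epsilon\to0$ and $s\to\dim E$.
\end{proof}

\subsection{Sharpness of Theorem \ref{interior}}
We modify the arithmetic examples of Kaufman and Mattila \cite{KM75} by taking cones with a dense sequence of vertices on a line. Write $s=m+1+(k-1)\alpha$ with $0\le\alpha\le1$. Choose integers $N_i,Q_i\to\infty$ with $\log N_i/\log(N_iQ_i)\to\alpha$. Let $\eta=1/(100k)$, and let $\|\cdot\|$ denote the sup-norm distance to the integer lattice. For $r\in\R$ define
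\begin{align*}
F_i(r)&=\Big\{(x_1,x',w)\in[0,1]\times[0,1]^{k-1}\times[1,2]:\ \Big\|\frac{N_iQ_i(x_1-r)}w\Big\|\le\eta,\ \Big\|\frac{N_ix'}w\Big\|\le\frac\eta{Q_i}\Big\},\\
\Gamma_i&=\Big\{(v,c)\in[0,1]^{k-1}\times[0,1]:\ \|Q_iv\|\le\frac\eta{N_i},\ \Big\|N_iQ_ic-\frac12\Big\|\le\eta\Big\}.
\end{align*}
For points of these two sets, the number
\[
\frac{N_iQ_i}w(x_1+v\cdot x'-cw-r)=\frac{N_iQ_i(x_1-r)}w+(Q_iv)\cdot\frac{N_ix'}w-N_iQ_ic
\]
lies within $3k\eta$ of $\Z+\frac12$. Hence
\begin{equation}\label{omit}
x_1+v\cdot x'-cw\ne r\quad\text{for }(x_1,x',w)\in F_i(r),\ (v,c)\in\Gamma_i .
\end{equation}

Fix $r$. Let $\rho_i$ be a product of continuous periodic bumps of mean one in the variables $(x_1-r)/w$ and $x'/w$, supported where the inequalities defining $F_i(r)$ hold. Then $\rho_i\to1$ weakly. A bump of period $1/N_i$ and width comparable to $1/(N_iQ_i)$ gives mass $\lesssim\ell^{\alpha-o(1)}$ to intervals of length $\ell\le1$, where $o(1)\to0$ as $i\to\infty$. So $\rho_i$ gives mass $\lesssim\ell^{s_1-o(1)}$ to balls of radius $\ell$ in the box, where $s_1=2+(k-1)\alpha$. It follows that, for continuous $\varphi\ge0$ supported in the box,
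\[
\int\varphi\rho_i\to\int\varphi,\qquad I_\sigma(\varphi\rho_i)\to I_\sigma(\varphi)\quad(0<\sigma<s_1).
\]
The same holds for $\Gamma_i$, with $s_1$ replaced by $s_2=1+(k-1)(1-\alpha)$.

Let $(r_j)$ be dense in $\R$. Start from a continuous probability density in each box. At step $j$, multiply the two densities by the functions just described for $F_{i_j}(r_j)$ and $\Gamma_{i_j}$. Take $i_j$ so large that each mass changes by less than $4^{-j}$, and so do the energies of orders $s_1-1/l$ and $s_2-1/l$ respectively, for $2\le l\le j$. Weak limits are nonzero measures on
\[
F=\bigcap_jF_{i_j}(r_j),\qquad\Gamma=\bigcap_j\Gamma_{i_j}
\]
for which all these energies are finite. So $\dim F\ge s_1$ and $\dim\Gamma\ge s_2$.

Put $E=F\times[0,1]^{m-1}\subset\R^n$, so that $\dim E\ge s$. Suppose $W\in G(n,m)$ contains a vector $(1,v,-c,0)$ with $(v,c)\in\Gamma$. By \eqref{omit}, the inner product with this vector omits every $r_j$ on $E$, and so $W\in\mathcal E(E)$. In a standard chart of $G(n,m)$ these $W$ form a copy of $\Gamma\times\R^{k(m-1)}$. Hence
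\[
\dim\mathcal E(E)\ge s_2+k(m-1)=m(n-m)+m+1-s .
\]
By \eqref{exceptional} we must have $\dim E=s$ and equality here. This completes the proof of Theorem \ref{interior}.\qed

\end{document}
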